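\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[left=75pt,right=75pt]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}_{\sigma\sigma'}}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title[The reaction front of annihilating random walks]{Width and profile of the reaction front for two-type annihilating random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two species of random walks on $\Z^d$ start in complementary half-spaces and annihilate on contact. For $d\geq2$ and arbitrary positive jump rates, we prove that the reaction front has the G\'alfi--R\'acz profile, with width $t^{1/6}$ if $d\geq3$ and $t^{1/6}(\log t)^{1/3}$ if $d=2$; for unequal rates a set of times of density zero is excluded. For $d=1$ and equal rates, we prove that the position of the front is asymptotically Gaussian at the scale $t^{1/4}(\log t)^{1/2}$. All constants are explicit.
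\end{abstract}

\maketitle

\section{Introduction}

Consider the particle system on $\Z^d$ modeling the reaction
\[
A+B\longrightarrow\emptyset .
\]
A particle of type $\sigma\in\{A,B\}$ jumps to each neighboring site at rate $D_\sigma$. If it lands on a site occupied by the other type, it disappears together with one of the occupants. Initially, the $A$-particles fill the half-space $\{x_1\leq0\}$ with density $a$ and the $B$-particles fill $\{x_1\geq1\}$ with density $b$.

Let $\xi_t(x)$ be the number of $A$-particles minus the number of $B$-particles at $x$ at time $t$. The mean densities $u_t=\E\xi_t^+$ and $v_t=\E\xi_t^-$ and the mean annihilation rate
\begin{equation}\label{def:R}
R_t(x)=\sum_{y\sim x}\E\left[D_A\xi_t^+(y)\one_{\xi_t(x)<0}+D_B\xi_t^-(y)\one_{\xi_t(x)>0}\right]
\end{equation}
depend only on $n=x_1$. With $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, they satisfy
\begin{equation}\label{eq:mean}
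\begin{cases}
\partial_t u=D_A\Delta u-R,\\
\partial_t v=D_B\Delta v-R.
\end{cases}
\end{equation}
This system is not closed. The problem is to find the width and the shape of the zone where $R_t$ is concentrated, the \emph{reaction front}, as $t\to+\infty$.

G\'alfi and R\'acz \cite{GR} postulated the law of mass action $R=kuv$ and found a width of order $t^{1/6}$. For the particle system, their answer has been predicted to be correct if $d\geq3$ \cite{CD}, to need a factor $(\log t)^{1/3}$ if $d=2$ \cite{Kr}, and to be replaced by $t^{1/4}(\log t)^{1/2}$ if $d=1$ \cite{BHC}. We prove these three predictions.

Our starting point is the treatment of strongly competing populations by Girardin and Hilhorst \cite{GH}. A linear combination of the two equations eliminates the interaction, segregation turns it into a scalar equation whose diffusion rate depends on the sign of the unknown, and the monotonicity of the profiles controls the passage to the limit. Here, with
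\[
z=u-v,\qquad m=\min(u,v),\qquad\Phi(z)=D_Az^+-D_Bz^-,
\]
the combination is
\begin{equation}\label{eq:comb}
\partial_tz=\Delta\big(\Phi(z)+(D_A-D_B)m\big).
\end{equation}
We will perform the same elimination on the pair correlations. The terms involving three particles then cancel, and each of the remaining terms has a sign. This gives a sharp lower bound for the reaction rate, from which we recover the law of mass action inside the front.

\subsection{The outer solution and the inner scales}
Let $Z$ be the self-similar solution of $\partial_tZ=\partial_{xx}\Phi(Z)$ with initial value $a\one_{x<0}-b\one_{x>0}$. It vanishes at $X(t)=2\gamma\sqrt t$ and is given by
\[
Z(x,t)=\begin{cases}
a-a\,\dfrac{\erfc(-x/\sqrt{4D_At})}{\erfc(-\gamma/\sqrt{D_A})}&\text{if }x\leq X(t),\\[3mm]
-b+b\,\dfrac{\erfc(x/\sqrt{4D_Bt})}{\erfc(\gamma/\sqrt{D_B})}&\text{if }x\geq X(t).
\end{cases}
\]
The fluxes on the two sides of $X(t)$ must have a common value
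\begin{equation}\label{def:J}
J(t)=a\sqrt{\frac{D_A}{\pi t}}\frac{e^{-\gamma^2/D_A}}{\erfc(-\gamma/\sqrt{D_A})}
=b\sqrt{\frac{D_B}{\pi t}}\frac{e^{-\gamma^2/D_B}}{\erfc(\gamma/\sqrt{D_B})}.
\end{equation}
This determines $\gamma$, because $e^{-r^2}/\erfc r$ increases from $0$ to $+\infty$.

For $d\geq3$, let $G$ be the Green function of $\Z^d$, so that $-\Delta G=\delta_0$. We define
\[
k(t)=\begin{cases}
\dfrac{D_A+D_B}{G(0)}&\text{if }d\geq3,\\[3mm]
\dfrac{12\pi(D_A+D_B)}{\log t}&\text{if }d=2,
\end{cases}
\qquad
w(t)=\left(\frac{D_AD_B}{k(t)J(t)}\right)^{1/3}.
\]
For $d=1$ and $D_A=D_B=D$, we define instead
\[
w(t)=\left(\frac{D\log t}{4\pi J(t)}\right)^{1/2}.
\]
Finally, the G\'alfi--R\'acz profile $\phi$ is the unique solution (see Appendix \ref{app}) of
\begin{equation}\label{eq:profile}
\phi''=\phi(\phi+y)\ \text{ in }\R,\qquad\phi\geq y^-,\qquad\lim_{y\to\pm\infty}(\phi(y)-y^-)=0.
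\end{equation}
The function $\phi''(y)=\phi(y)\phi(-y)$ is a probability density.

\subsection{Standing assumptions}
Throughout the paper, the following holds.
\begin{enumerate}[label=$(\mathsf{A}_{\arabic*})$]
\item\label{ass:pos} The constants $D_A$, $D_B$, $a$, $b$ are positive.
\item\label{ass:poi} The initial numbers of particles at the different sites are independent Poisson variables.
\end{enumerate}

\subsection{Statement of the main results}
Let $N(T)=\int_0^T\sum_{n\in\Z}R_t(n)\dd t$ be the mean number of annihilations per unit area up to time $T$.

\begin{thm}\label{thm:main}
Let $d\geq2$. There is a set $E\subset(0,+\infty)$ with $|E\cap(0,T)|=o(T)$ such that, as $t\to+\infty$ outside $E$ and with $n=\lfloor X(t)+w(t)y\rfloor$,
\begin{gather}
\frac{D_Au_t(n)}{J(t)w(t)}\to\phi(y),\qquad\frac{D_Bv_t(n)}{J(t)w(t)}\to\phi(-y)\qquad\text{locally uniformly in }y,\label{eq:conv_dens}\\
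\frac{w(t)R_t(n)}{J(t)}\to\phi(y)\phi(-y)\qquad\text{in }L^1(\R,\mathrm{d}y).\label{eq:conv_rate}
\end{gather}
Furthermore,
\begin{enumerate}
\item $N(T)\sim\int_0^TJ$;
\item if $(t,n)$ has the law $N(T)^{-1}R_t(n)\dd t$ on $(0,T)\times\Z$, then the law of $(n-X(t))/w(t)$ converges to $\phi(y)\phi(-y)\dd y$ as $T\to+\infty$;
\item if $D_A=D_B$, then \eqref{eq:conv_dens} holds without exceptional set, and so does \eqref{eq:conv_rate} in $L^1_{\mathrm{loc}}(\R)$ once $R_t$ is replaced by its average over $[t,t+w(t)^2]$.
\end{enumerate}
\end{thm}

In dimension one the two species never cross each other, and the width is due to the wandering of the point that separates them.

\begin{thm}\label{thm:one}
Let $d=1$ and $D_A=D_B$. Let $X_t^A$ and $X_t^B$ be the positions of the rightmost $A$-particle and of the leftmost $B$-particle. Then, as $t\to+\infty$,
\[
\left(\frac{X^A_t-X(t)}{w(t)},\frac{X^B_t-X(t)}{w(t)}\right)\to(\mathcal N,\mathcal N)\quad\text{in law},
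\]
where $\mathcal N$ is a standard normal variable.
\end{thm}

In the symmetric case the constants take the following form.

\begin{cor}
If $a=b$ and $D_A=D_B=D$, the front is centered at the origin and its width is
\[
\left(\frac{\sqrt{Dt}\,\log t}{4\sqrt\pi\,a}\right)^{1/2},\qquad
\left(\frac{\sqrt{Dt}\,\log t}{24\sqrt\pi\,a}\right)^{1/3},\qquad
\left(\frac{G(0)\sqrt{\pi Dt}}{2a}\right)^{1/3}
\]
for $d=1$, $d=2$ and $d\geq3$ respectively.
\end{cor}

\subsection{Organization of the paper}
Sections \ref{sec:main} and \ref{sec:one} contain the proofs of the two theorems. Section \ref{sec:disc} relates them to earlier work and lists what remains open.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Each subsection establishes one step. The constants $c,C>0$ depend only on the parameters of the model. Sections \ref{sec:signs} and \ref{sec:eq} are valid for all $d\geq1$.

We use the construction of \cite[Section 2]{CRS}. Each particle receives in advance an independent path and an independent priority, uniform in $[0,1]$. It follows its path as long as it is alive, and a particle that lands among opponents annihilates with the one of highest priority. The infinite system is well defined and is the local limit of the systems started in large boxes. Since $\xi_t^+(x)$ and $\xi_t^-(x)$ are dominated by Poisson variables of means $a$ and $b$, all moments are bounded and pass to this limit.

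An annihilation in $\{x_1\geq1\}$ consumes an $A$-particle that has entered this half-space, and symmetrically. By Doob's inequality for the paths,
\begin{equation}\label{eq:N}
N(T)\leq C\sqrt T,\qquad\int_0^T\sum_{|n|>M\sqrt T}R_t(n)\dd t\leq\frac{C\sqrt T}{M}\quad(M,T\geq1).
\end{equation}

\subsection{Monotonicity of the profiles and signs of the correlations}\label{sec:signs}
Let $P_{\sigma\sigma'}(x,y)$ be the mean number, at time $t$, of ordered pairs of distinct living particles, the first of type $\sigma$ at $x$ and the second of type $\sigma'$ at $y$. We claim that $u_t$ is nonincreasing, that $v_t$ is nondecreasing, and that the four functions
\begin{equation}\label{eq:signs}
\begin{aligned}
\Gamma_{AA}&=P_{AA}-u\otimes u,&\qquad\Gamma_{AB}&=u\otimes v-P_{AB},\\
\Gamma_{BB}&=P_{BB}-v\otimes v,&\Gamma_{BA}&=v\otimes u-P_{BA}
\end{aligned}
\end{equation}
are nonnegative.

\begin{proof}
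We first recall the comparison principle \cite[Lemma 3]{CRS}. Take two finite systems with common paths and priorities, whose sets of living particles satisfy $\mathcal A_1\subset\mathcal A_2$ and $\mathcal B_1\supset\mathcal B_2$. These inclusions persist. Indeed, let an $A$-particle jump. If it is alive only in the second system, the jump can only remove it and shrink $\mathcal B_2$. If it is alive in both and meets no element of $\mathcal B_2$, only $\mathcal A_1$ and $\mathcal B_1\setminus\mathcal B_2$ can shrink. Otherwise it dies in both systems, and two nested sets remain nested when each loses its maximal element. Jumps of $B$-particles are symmetric.

Shifting the initial law to the right adds $A$-particles and removes $B$-particles. Hence $u_t$ and $v_t$ are monotone.

For \eqref{eq:signs}, it suffices to consider a system started in a box. Its marked paths form a finite Poisson process $\omega$. For an additional marked path $p$, let $I_p(\omega)$ be the indicator that $p$ is alive at time $t$ in $\omega+\delta_p$. By the Mecke equation \cite[Theorem 4.4]{LP}, $u(x)$ and $v(x)$ are the integrals of $\E I_p$, with respect to the intensity of $\omega$, over the paths of the relevant type that are at $x$ at time $t$. Likewise $P_{\sigma\sigma'}(x,y)$ is the double integral of
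\[
\E\big[I_p(\omega+\delta_{p'})\,I_{p'}(\omega+\delta_p)\big].
\]
Call a function of $\omega$ increasing if it is nondecreasing in the $A$-paths and nonincreasing in the $B$-paths. Two bounded increasing functions have a nonnegative covariance, by the Harris inequality \cite[Theorem 20.4]{LP}. Now $I_p$ is increasing if $p$ has type $A$, and $-I_p$ is increasing if $p$ has type $B$. For equal types, the above expectation is therefore at least $\E[I_pI_{p'}]\geq\E I_p\,\E I_{p'}$. For opposite types, it is at most $\E[I_pI_{p'}]\leq\E I_p\,\E I_{p'}$.
\end{proof}

\subsection{Elimination of the reaction from the correlations}\label{sec:eq}
Let $\Gamma$ be the sum of the four functions \eqref{eq:signs} and let $\LL=D_\sigma\Delta_x+D_{\sigma'}\Delta_y$. Then
\begin{equation}\label{eq:Gamma}
\partial_t\Gamma=\sum_{\sigma,\sigma'}\LL\Gamma_{\sigma\sigma'}+2R(x)\one_{x=y},\qquad\Gamma|_{t=0}=0.
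\end{equation}

\begin{proof}
With $\vartheta=D_Au+D_Bv$, the definitions give
\begin{align}
\Cov(\xi(x),\xi(y))&=\Gamma(x,y)+(u+v)(x)\one_{x=y},\label{eq:cov}\\
\Cov(\Phi(\xi(x)),\xi(y))&=\sum_{\sigma,\sigma'}D_\sigma\Gamma_{\sigma\sigma'}(x,y)+\vartheta(x)\one_{x=y}.\notag
\end{align}
By \ref{ass:poi}, $\Gamma$ vanishes initially. A jump from $x$ to $y$ changes $\xi$ by $\pm(\delta_y-\delta_x)$, whether or not it causes an annihilation. Thus the drift of $\xi$ is $\Delta\Phi(\xi)$. For a finitely supported $F$, the derivative of $\sum F(x,y)\Cov(\xi(x),\xi(y))$ is then the sum of $\sum_{\sigma,\sigma'}\sum\Gamma_{\sigma\sigma'}\LL F$, of the diagonal part of the drift,
\[
\sum_x\vartheta(x)\sum_{y\sim x}\big(F(y,x)+F(x,y)-2F(x,x)\big),
\]
and of the quadratic variation,
\[
\sum_x\vartheta(x)\sum_{y\sim x}\big(F(x,x)+F(y,y)-F(x,y)-F(y,x)\big).
\]
The last two expressions add up to $\sum_xF(x,x)\Delta\vartheta(x)$. It remains to subtract $\partial_t(u+v)=\Delta\vartheta-2R$.
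\end{proof}

Consider the pairs $(x,y)$ modulo simultaneous translations orthogonal to the first axis, and let $\langle\cdot,\cdot\rangle$ be the $\ell^2$ product on the quotient. The operators $\LL$ are symmetric there. The function $F=e^{-\varepsilon(|x_1|+|x-y|)}$ satisfies $|\LL F|\leq C\varepsilon F$. Testing \eqref{eq:Gamma} against it, using \eqref{eq:signs} and Gronwall's lemma, and letting $\varepsilon\to0$, we get
\begin{equation}\label{eq:mass}
\langle\Gamma(t),1\rangle\leq2N(t).
\end{equation}
Consequently, whenever $F$ and $\partial_tF$ are bounded,
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\langle\Gamma,F\rangle=\sum_{\sigma,\sigma'}\langle\Gamma_{\sigma\sigma'},(\partial_t+\LL)F\rangle+2\langle R\one_{x=y},F\rangle.
\end{equation}
Since no site carries both types, we also have
\begin{equation}\label{eq:diag}
\Gamma_{AB}(x,x)=\Gamma_{BA}(x,x)=u(x)v(x).
\end{equation}

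\subsection{The lower bound for the reaction rate}
Let $L=T^{1/6}\log T$. We show that, as $T\to+\infty$,
\begin{gather}
k(T)\int_0^T\sum_nu_t(n)v_t(n)\dd t\leq C\sqrt T,\label{eq:crude}\\
k(T)\int_{\sqrt T}^T\sum_{|n-X(t)|\leq L}u_t(n)v_t(n)\dd t\leq N(T)+o(\sqrt T).\label{eq:sharp}
\end{gather}

\begin{proof}
If $d\geq3$, take $F=G(x-y)\geq0$ in \eqref{eq:weak}. Then $\LL F=-(D_\sigma+D_{\sigma'})\one_{x=y}$, and \eqref{eq:signs} and \eqref{eq:diag} give
\[
0\leq\langle\Gamma(T),F\rangle\leq-2(D_A+D_B)\int_0^T\sum_nuv\dd t+2G(0)N(T).
\]
Both estimates follow.

Let $d=2$. Take $F=G_T(x-y)$, where $(T^{-1}-\Delta)G_T=\delta_0$, so that $0\leq G_T\leq C\log T$. The same computation, with \eqref{eq:mass} for the additional term, gives \eqref{eq:crude}.

For \eqref{eq:sharp} we need a test function localized near the front. Fix $\kappa\in(0,1)$ with $\kappa^2>|D_A-D_B|/(D_A+D_B)$ and set, for $\sqrt T\leq t\leq T$,
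\[
Y=L^{-1}\big(x_1-X(t),\ y_1-X(t),\ \kappa(x_2-y_2)\big)\in\R^3.
\]
On functions of $Y$, the operator $L^2\LL$ is a discretization of $\sum_i\lambda_i\partial_i^2$, where $\lambda=(D_\sigma,D_{\sigma'},\kappa^2(D_\sigma+D_{\sigma'}))$. By the choice of $\kappa$, there is $\eta>0$ such that $\sum_i\lambda_i>(2+\eta)\max_i\lambda_i$ for all four pairs of types. Hence $\psi=(1+|Y|^2)^{-\eta/2}$ satisfies $\sum_i\lambda_i\partial_i^2\psi\leq-c(1+|Y|)^{-\eta-2}$. Moreover $|\partial_t\psi|\leq Ct^{-1/2}L^{-1}(1+|Y|)^{-\eta-1}$. By Taylor's formula and Young's inequality, for large $T$,
\begin{equation}\label{eq:psi}
(\partial_t+\LL)\psi\leq-cL^{-2}(1+|Y|)^{-\eta-2}+C/t.
\end{equation}

Let $h(x)=(1+|x|^2)^{1/2}$ on $\Z^2$. Then $\Delta h\geq c/h$, by strict convexity and Taylor's formula. Let $q$ be the potential kernel, normalized by $\Delta q=\delta_0$ and $q(0)=0$. It satisfies $q=\frac1{2\pi}\log h+O(1)$ and $|\nabla q|\leq C/h$ \cite[Theorem 4.4.4]{LL}. From now on $h$ and $g=\frac1{2\pi}\log L-q$ are evaluated at $x-y$. Where $|Y|\leq7$, we have $h\leq CL$ and $-C\leq g\leq CL/h$.

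Let $\chi(Y)\in[0,1]$ be smooth, equal to $1$ for $|Y|\leq2$ and to $0$ for $|Y|\geq3$, and let $\tilde\chi(Y)=\chi(Y/2)$. Since $t^{-1/2}\log L\leq L^{-1}$, the discrete product rule gives
\begin{align*}
(\partial_t+\LL)(\chi g)&\leq-(D_\sigma+D_{\sigma'})\chi\one_{x=y}+\frac{C\tilde\chi}{Lh},\\
(\partial_t+\LL)\Big(\frac{\tilde\chi h}L\Big)&\geq\frac{c\tilde\chi}{Lh}-\frac C{L^2}\one_{|Y|\leq7}.
\end{align*}
Set $F=\chi g-K_1\tilde\chi h/L+K_2\psi$, choosing first $K_1$ and then $K_2$ large, independently of $T$. By \eqref{eq:psi},
\[
0\leq F\leq\frac{\log L}{2\pi}+C,\qquad(\partial_t+\LL)F\leq-(D_\sigma+D_{\sigma'})\chi\one_{x=y}+\frac Ct.
\]
We integrate \eqref{eq:weak} over $[\sqrt T,T]$ and use \eqref{eq:N} and \eqref{eq:mass}:
\[
(D_A+D_B)\int_{\sqrt T}^T\sum_{|n-X(t)|\leq L}uv\dd t\leq\frac{\log L}{2\pi}N(T)+C\sqrt T.
\]
As $\log L\sim\frac16\log T$, this is \eqref{eq:sharp}.
\end{proof}

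\subsection{The upper bound for the reaction rate}
Let $\tau=t^{1/3}(\log t)^{-4}$ and $r_0=\lceil\sqrt\tau\log t\rceil$, so that $\sqrt\tau\leq r_0=o(w(t))$. As $t\to+\infty$, uniformly in $t'\geq\tau$ and $n$,
\begin{equation}\label{eq:upper}
R_{t'}(n)\leq(1+o(1))\,k(t)\,u_{t'-\tau}(n-r_0)\,v_{t'-\tau}(n+r_0)+O(t^{-2}).
\end{equation}

\begin{proof}
By \eqref{def:R}, $R(x)\leq\sum_{y\sim x}(D_AP_{AB}(y,x)+D_BP_{AB}(x,y))$. Two opponents alive at time $t'$ were alive at time $t'-\tau$, and their paths have not met in between. Let $S,S'$ be independent walks with rates $D_A,D_B$ started from $x,y$. By reversibility and by $\Gamma_{AB}\geq0$ at time $t'-\tau$,
\[
P_{AB}(x,y)\big|_{t'}\leq\E\big[u_{t'-\tau}(S_\tau)\,v_{t'-\tau}(S'_\tau)\,\one_{S\neq S'\text{ on }[0,\tau]}\big].
\]
The probability that one of the walks moves by more than $r_0-1$ is $O(t^{-2})$. By the monotonicity of $u$ and $v$, we obtain \eqref{eq:upper} with the prefactor $2d(D_A+D_B)e_\tau$, where $e_\tau$ is the probability that $S-S'$, started next to $0$, avoids $0$ up to time $\tau$. If $d\geq3$, then $e_\tau\to1/(2dG(0))$. If $d=2$, then $e_\tau\sim\pi/\log\tau$ \cite{DE}. In both cases the prefactor is equivalent to $k(t)$.
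\end{proof}

\subsection{Segregation and the outer limit}
Write $Z_t(n)=Z(n-\frac12,t)$. We prove that
\begin{equation}\label{eq:outer}
k(T)\int_0^T\left(\|u_t-Z_t^+\|_{\ell^2(\Z)}^2+\|v_t-Z_t^-\|_{\ell^2(\Z)}^2\right)\mathrm dt\leq C\sqrt T,\qquad N(T)\sim\int_0^TJ.
\end{equation}

\begin{proof}
The average $\tilde Z_t(n)=\int Z(n-\frac12+x,t)(1-|x|)^+\dd x$ solves $\partial_t\tilde Z_t=\Delta\Phi(Z_t)$ exactly, and $\|\tilde Z_t-Z_t\|_2^2\leq C(1+t)^{-1/2}$. Let $H_t(n)=\sum_{j\leq n}(z_t-\tilde Z_t)(j)$. Then $H_0$ is finitely supported. By \eqref{eq:comb}, $\partial_tH$ is the discrete gradient of $\Phi(z)-\Phi(Z)+(D_A-D_B)m$, which is summable by \eqref{eq:mean} and \eqref{eq:N}. As $\Phi$ is bi-Lipschitz and increasing,
\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}\|H\|_2^2&=-\sum_n(z-\tilde Z)\big(\Phi(z)-\Phi(Z)+(D_A-D_B)m\big)\\
&\leq-c\|z-Z\|_2^2+C\|m\|_2^2+C(1+t)^{-1/2}.
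\end{align*}
We have $m^2\leq uv$, $u=z^++m$ and $v=z^-+m$. The first assertion thus follows from \eqref{eq:crude}.

In particular, in the variables $(n/\sqrt T,t/T)$, $u$ converges to $Z^+$ in $L^2_{\mathrm{loc}}$. By \eqref{eq:mean}, the measure $T^{-1/2}R_t(n)\dd t$ converges vaguely, on $\R\times[0,+\infty)$, to $(D_A\partial_{xx}-\partial_t)Z^+=J(t)\delta_{X(t)}$. It is tight in space by \eqref{eq:N}, which gives the second assertion.
\end{proof}

\subsection{Existence of inner limit points}\label{sec:points}
With $X,J,w$ evaluated at $t$, define
\[
(U^t,V^t,\rho^t)(y,s)=\left(\frac{D_Au}{Jw},\frac{D_Bv}{Jw},\frac{wR}{J}\right)\quad\text{at site }\lfloor X+wy\rfloor\text{ and time }t+w^2s.
\]
Let $t$ be random in $[T^{3/4},T-T^{3/4}]$, with density proportional to $J(t)$. Up to Section \ref{sec:improve}, $\E$ refers to this choice.

We claim that the laws of $(U^t,V^t,\rho^t)$ are tight as $T\to+\infty$, with the topology of $L^2_{\mathrm{loc}}(\R^2)$ for the first two components and the vague topology of measures for the third. Every limit $(U,V,\rho)$ is invariant in law under translations of $s$, solves
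\begin{equation}\label{eq:inner}
\partial_sU=D_A(\partial_{yy}U-\rho),\qquad\partial_sV=D_B(\partial_{yy}V-\rho),
\end{equation}
and satisfies
\begin{equation}\label{eq:moments}
\E\int_0^1\left(\|(U-y^-,V-y^+)\|_{L^2(\R)}^2+\|(U-y^-,V-y^+)\|_{L^\infty(\R)}^3\right)\mathrm ds<+\infty.
\end{equation}

\begin{proof}
For bounded $s$, the map $t\mapsto t'=t+w(t)^2s$ has derivative $1+o(1)$, and the laws of $t$ and $t'$ are at total variation distance $o(1)$. Also $J(t')\sim J(t)$, $w(t')\sim w(t)$ and $X(t')-X(t)=o(w)$. This will give the invariance. It also shows that the rescaled versions of $D_AZ^+$ and $D_BZ^-$ converge locally uniformly to $y^-$ and $y^+$.

The function $Z_t^+$ is $CJ$-Lipschitz and $u_t$ is monotone. If $|u_t-Z_t^+|=\delta$ at one site, then $|u_t-Z_t^+|\geq\delta/2$ on at least $c\delta/J$ sites. Therefore $\|u_t-Z_t^+\|_\infty^3\leq CJ\|u_t-Z_t^+\|_2^2$, and similarly for $v_t$. Since $kJw^3=D_AD_B$, \eqref{eq:outer} now yields, for all $M,S\geq1$,
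\[
\limsup_{T\to+\infty}\E\int_{-S}^S\left(\|U^t-y^-\|^2_{L^2(-M,M)}+\|U^t-y^-\|^3_{L^\infty(-M,M)}\right)\mathrm ds\leq CS,
\]
and the same for $V^t-y^+$.

The triple $(U^t,V^t,\rho^t)$ solves \eqref{eq:inner} with $\partial_{yy}$ replaced by the second difference of step $1/w$. Testing this equation bounds $\rho^t\geq0$ in $L^1_{\mathrm{loc}}$, and then $\partial_sU^t$ and $\partial_sV^t$ locally in $L^1_sH^{-3}_y$. By monotonicity, $U^t$ and $V^t$ are locally bounded in $L^3_sBV_y$. All these bounds hold in probability. By the Aubin--Lions lemma \cite{Si} they give compactness in $L^1_{\mathrm{loc}}$, hence in $L^2_{\mathrm{loc}}$ by interpolation. Fatou's lemma gives \eqref{eq:moments}.
\end{proof}

By Skorokhod's theorem we may assume that the convergence, along a subsequence, is almost sure.

\subsection{The law of mass action}
Almost surely, $\rho=UV$.

\begin{proof}
In the inner variables, \eqref{eq:upper} reads
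\begin{equation}\label{eq:upper2}
\rho^t(y,s)\leq(1+o(1))\,U^t\Big(y-\frac{r_0}w,s-\frac\tau{w^2}\Big)V^t\Big(y+\frac{r_0}w,s-\frac\tau{w^2}\Big)+o(1).
\end{equation}
The right-hand side converges to $UV$ in $L^1_{\mathrm{loc}}$, so $\rho\leq UV$.

Let $\chi\geq0$ be a smooth compactly supported function equal to $1$ near $0$, and let $\zeta\geq0$ be a test function of integral $1$. Test the first equation of \eqref{eq:inner} against $\chi(y/M)\zeta(s)$ and take expectations. The time derivative disappears by invariance. Since $(y^-)''=\delta_0$, \eqref{eq:moments} gives $\E\iint\rho\,\chi(y/M)\zeta(s)=1+O(1/M)$. Hence
\[
\E\int_0^1\!\!\int_\R\rho=1.
\]
On the other hand, the integral of $U^tV^t$ in $y$ is the corresponding sum of $k(t)uv/J(t)$, and $k(t)/k(T)\to1$ in probability. As $w=o(L)$, Fatou's lemma, \eqref{eq:sharp} and \eqref{eq:outer} give
\[
\E\int_0^1\!\!\int_\R UV\leq\lim_{T\to+\infty}\frac{N(T)}{\int_0^TJ}=1.
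\]
The inequality $\rho\leq UV$ is therefore an equality.
\end{proof}

\subsection{Uniqueness of the limit point}
Almost surely, $U=\phi(y)$ and $V=\phi(-y)$.

\begin{proof}
The functions $U,V$ are nonnegative subsolutions of heat equations. They are thus locally bounded, and then smooth. For $y_0\in\R$, set
\[
\phi_0=\phi(y-y_0),\qquad\alpha=U-\phi_0,\qquad\beta=\phi(y_0-y)-V.
\]
The pair $(\alpha,\beta)$ solves the cooperative linear system
\begin{equation}\label{eq:coop}
\begin{cases}
\partial_{yy}\alpha-D_A^{-1}\partial_s\alpha-V\alpha+\phi_0\beta=0,\\
\partial_{yy}\beta-D_B^{-1}\partial_s\beta+V\alpha-\phi_0\beta=0.
\end{cases}
\end{equation}
If $(\alpha,\beta)$ is replaced by $(\alpha^+,\beta^+)$, the left-hand sides become nonnegative measures, by Kato's inequality. Their sum is
\[
\partial_{yy}(\alpha^++\beta^+)-\partial_s(D_A^{-1}\alpha^++D_B^{-1}\beta^+).
\]
Tested against $\chi(y/M)\zeta(s)$, it has expectation $O(1/M)$, again by invariance and \eqref{eq:moments}. So both measures vanish almost surely. This holds simultaneously for all rational $y_0$, hence for all $y_0$ by continuity.

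Thus $(\alpha^+,\beta^+)$ and $(\alpha^-,\beta^-)$ are nonnegative solutions of \eqref{eq:coop}. Take a point $(y_1,s_1)$ where $U>0$; by \eqref{eq:moments}, $s_1$ can be arbitrarily large. Choose $y_0$ such that $\alpha(y_1,s_1)=0$. The strong maximum principle gives $\alpha^+=\alpha^-=0$ for $s\leq s_1$. Since $U-y^-\in L^2(\R)$ for almost every $s$, necessarily $y_0=0$. Hence $U=\phi$, and $V=\phi''/\phi=\phi(-y)$.
\end{proof}

\subsection{Improvement of the convergence}\label{sec:improve}
We can now prove all assertions of the theorem except (3).

\begin{proof}
The limit is unique, so the whole family converges. By \eqref{eq:upper2}, $(\rho^t-\phi'')^+\to0$ in $L^1_{\mathrm{loc}}$. Together with the vague convergence, this gives $\rho^t\to\phi''$ in $L^1_{\mathrm{loc}}$. By \eqref{eq:outer}, $\limsup\E\int_0^1\int_\R\rho^t\leq1=\int\phi''$. Scheff\'e's lemma then gives
\[
\E\int_0^1\|\rho^t(\cdot,s)-\phi''\|_{L^1(\R)}\dd s\to0.
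\]
Next, monotone functions of $y$ that converge in $L^2_{\mathrm{loc}}$ to a continuous function converge locally uniformly. Replace $t$ by $t+w^2s$, with $s$ uniform in $[0,1]$. By the first paragraph of the proof in Section \ref{sec:points}, \eqref{eq:conv_dens} and \eqref{eq:conv_rate} hold in probability with respect to $t$.

The uniform law on $[T^{3/4},T-T^{3/4}]$ has a bounded density with respect to the law of $t$. So, for a metric describing these convergences, the times at which the error exceeds a given $\varepsilon$ have density zero. A diagonal argument provides $E$. Assertion (1) is in \eqref{eq:outer}, and (2) follows from (1) and \eqref{eq:conv_rate}, because $\int_{E\cap(0,T)}J=o(\sqrt T)$.
\end{proof}

\subsection{Equal jump rates}
Let $D_A=D_B$; after a change of time, both equal $1$. We prove that, for every $d\geq1$ and large $t$,
\begin{equation}\label{eq:overlap}
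\|m_t\|_\infty\leq CJ(t)w(t),
\end{equation}
and we deduce assertion (3).

\begin{proof}
Now $z$ solves the discrete heat equation. Thus $z_t=Z_t+O(J)$ and $|\partial_tz|\leq C/t$. By monotonicity, $|\nabla u|+|\nabla v|=|\nabla z|\leq CJ$. As $u$ and $v$ are subsolutions,
\begin{equation}\label{eq:onesided}
u_t\leq u_{t-\theta}+CJ\sqrt\theta,\qquad v_t\leq v_{t-\theta}+CJ\sqrt\theta\qquad(0\leq\theta\leq t/2).
\end{equation}
Let $\bar m=\sup_{[t/2,t]}\|m\|_\infty$. Consider a space-time box of width $r\geq1$ and duration $r^2$, with times in $[t/2,t]$. Test the equation for $u=z^++m$ against a spatial cutoff of scale $r$. This shows that
\begin{equation}\label{eq:box}
\text{the mass of $R$ in the box is at most }C(Jr^2+\bar mr).
\end{equation}

Let $p_\theta$ be the heat kernel of $\Z^d$. Equation \eqref{eq:Gamma} is now a heat equation for $\Gamma$. Duhamel's formula, \eqref{eq:signs} and \eqref{eq:diag} give
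\begin{equation}\label{eq:kernel}
u_t(n)v_t(n)\leq\int_0^t\sum_jK_\theta(n-j)R_{t-\theta}(j)\dd\theta,\qquad K_\theta(j)=\sum_{x_1=j}p_\theta(x)^2.
\end{equation}
Here $\sum_jK_\theta(j)=p_{2\theta}(0)$, and $K_\theta(j)\leq C\theta^{-(d+1)/2}e^{-|j|/\sqrt\theta}$ for $\theta\geq1$. Average \eqref{eq:kernel} over a box of width $w$ and duration $w^2$ ending at time $t$. By \eqref{eq:box}, and by \eqref{eq:N} for $\theta\geq t/8$, the ranges $\theta\leq w^2$ and $\theta\geq w^2$ contribute at most
\begin{equation}\label{eq:two}
C\Big(\frac Jw+\frac{\bar m}{w^2}\Big)\int_0^{w^2}p_{2\theta}(0)\dd\theta\qquad\text{and}\qquad C\sum_{\substack{r\in\{w,2w,4w,\dots\}\\ r\leq\sqrt t}}r^{1-d}\Big(J+\frac{\bar m}r\Big).
\end{equation}
Both quantities are at most $CJw(Jw+\bar m)$. For $d=1$, this is because $Jw^2$ is of order $\log t$. For $d\geq2$, it is because $kJw^3=1$ and
\begin{equation}\label{eq:kmass}
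\int_0^{w^2}p_{2\theta}(0)\dd\theta\sim\int_0^{\tau}p_{2\theta}(0)\dd\theta\sim\frac1k.
\end{equation}
By \eqref{eq:onesided} and the Lipschitz bound, $m_t(n)\leq\sqrt{uv}+CJw$ throughout the box ending at $(n,t)$. Hence $\|m_t\|_\infty^2\leq CJw(Jw+\bar m)$. For a fixed large $t_0$, the finite quantity $\Lambda=\sup_{t_0\leq t\leq T}\|m_t\|_\infty/(Jw)$ therefore satisfies $\Lambda^2\leq C(1+\Lambda)$. This proves \eqref{eq:overlap}.

Let $d\geq2$ and let $t\to+\infty$ along any sequence. By \eqref{eq:overlap} and the compactness argument of Section \ref{sec:points}, a subsequence of $(U^t,V^t,\rho^t)$ converges to a solution of \eqref{eq:inner} with $V=U+y$ and $0\leq U-y^-\leq C$. We still have $\rho\leq UV$, by \eqref{eq:upper2}.

For the converse we use \eqref{eq:kernel}. The second quantity in \eqref{eq:two} is $O(kw^{2-d}(Jw)^2)=o((Jw)^2)$. By \eqref{eq:kmass}, the range $\tau\leq\theta\leq w^2$ is negligible too, while $kK_\theta\one_{\theta\leq\tau}$ is an approximate identity in the inner variables. So $UV\leq\rho$.

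The bounded function $\alpha=U-\phi$ then solves $\partial_s\alpha=\partial_{yy}\alpha-(U+\phi(-y))\alpha$ in $\R^2$. Since $U+\phi(-y)\geq y^-+\phi(-y)\geq c$, the maximum principle gives $\alpha=0$. The Lipschitz bound and \eqref{eq:onesided} make the convergence of $U^t$ and $V^t$ locally uniform in $(y,s)$. Finally, $\rho^t$ converges in $L^1_{\mathrm{loc}}$ as in Section \ref{sec:improve}.
\end{proof}

\section{Proof of Theorem \ref{thm:one}}\label{sec:one}

We take $D_A=D_B=1$ and evaluate $J$ and $w$ at a large time $t$. Let $\ell=\lceil t^{1/4}\rceil$. Then $J\ell^2$ is of order $1$ and $w/\ell$ is of order $\sqrt{\log t}$. We locate the front by means of the signs of the local averages
\[
\xi(f_x)=\sum_n\xi(n)f_x(n),\qquad f_x(n)=\ell^{-1}(1-|n-x|/\ell)^+.
\]

\subsection{Variance of the local averages}
For $s\in[t/2,t]$ and $x\in\Z$,
\begin{equation}\label{eq:var}
\Var\xi_s(f_x)\leq CJ\big(\log t+|x-X(s)|/\ell\big).
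\end{equation}

\begin{proof}
The drift of $\xi$ is $\Delta\xi$. Hence $\xi_s(f_x)=\xi_0(e^{s\Delta}f_x)+\mathcal M$, where $\mathcal M$ is the final value of a martingale with bracket
\begin{equation}\label{eq:bracket}
\langle\mathcal M\rangle=\int_0^s|\xi_{s-\theta}|(g_\theta)\dd\theta,\qquad g_\theta(n)=\sum_{n'\sim n}\big(e^{\theta\Delta}f_x(n')-e^{\theta\Delta}f_x(n)\big)^2.
\end{equation}
With $r=(\ell^2+\theta)^{1/2}$, the gradient estimate for the heat kernel gives $g_\theta(n)\leq Cr^{-4}e^{-|n-x|/r}$. The initial term has variance $O(J)$, and the range $\theta\geq s/2$ contributes $O(J)$ to $\E\langle\mathcal M\rangle$. For $\theta\leq s/2$, \eqref{eq:overlap} gives
\[
\E|\xi_{s-\theta}(n)|=(|z|+2m)_{s-\theta}(n)\leq CJ\big(|n-X(s)|+r+w\big).
\]
This range thus contributes at most $CJ\int_0^sr^{-3}(|x-X(s)|+r+w)\dd\theta$, whence \eqref{eq:var}.
\end{proof}

\subsection{Convergence of the bracket}
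Fix $y\in\R$, and let $s=t$ and $x=\lfloor X(t)+wy\rfloor$. Constants may now depend on $y$. We claim that $\langle\mathcal M\rangle/(Jw)^2\to1$ in probability.

\begin{proof}
Let $\theta\leq t/2$, and let $\varepsilon(n)\in\{\pm1\}$ be the sign of $z_{t-\theta}(n)$. At time $t-\theta$, the field $|\xi|-\varepsilon\xi$ is nonnegative with mean $2m$, and $\varepsilon\xi$ has mean $|z|$. Therefore
\[
\E\big||\xi|(g_\theta)-|z|(g_\theta)\big|\leq2m(g_\theta)+\big(\Var\xi(\varepsilon g_\theta)\big)^{1/2}.
\]
All covariances are nonnegative by \eqref{eq:cov}. So the variance can only increase if $\varepsilon g_\theta$ is replaced by the following majorant of its modulus:
\[
C\ell r^{-4}\sum_{x'\in\ell\Z}e^{-|x'-x|/r}f_{x'}.
\]
By Minkowski's inequality, \eqref{eq:var} and \eqref{eq:overlap}, the above expectation is at most $Cr^{-3}\sqrt{J(\log t+r/\ell)}$. The integral of this bound in $\theta$ is $O(J\sqrt{\log t})=o((Jw)^2)$.

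It remains to evaluate $\int_0^{t/2}|z_{t-\theta}|(g_\theta)\dd\theta$. If $\sqrt t\log^3t\leq\theta\leq t/\log t$, then $w$ and $X(t)-X(t-\theta)$ are $o(\sqrt\theta)$, and $\theta=o(t)$. The local limit theorem gives, uniformly in this range,
\[
|z_{t-\theta}|(g_\theta)\sim2J\int_\R|q|\left(\partial_q\frac{e^{-q^2/4\theta}}{\sqrt{4\pi\theta}}\right)^2\mathrm dq=\frac J{2\pi\theta}.
\]
The other values of $\theta$ contribute $O(J\log\log t+Jw/\ell)$. The integral is thus equivalent to $\frac J{4\pi}\log t=(Jw)^2$.
\end{proof}

\subsection{The position of the front}
\begin{proof}
The jumps of the martingale are $O(\ell^{-2})=o(Jw)$. Martingales whose jumps tend uniformly to $0$ and whose final brackets tend to $1$ in probability have asymptotically standard normal final values \cite[Chapter VIII]{JS}. The term $\xi_0(e^{t\Delta}f_x)$ has mean $z_t(f_x)=-Jwy+o(Jw)$ and variance $o((Jw)^2)$. Hence
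\[
\frac{\xi_t(f_x)}{Jw}\to\mathcal N-y\quad\text{in law}.
\]
The walks have nearest-neighbor steps, so $X_t^A<X_t^B$. If $\xi_t(f_x)>0$, there is an $A$-particle within distance $\ell$ of $x$, and both positions exceed $x-\ell$. If $\xi_t(f_x)<0$, both are less than $x+\ell$. The probabilities of these two events tend to $\Prob(\mathcal N>y)$ and $\Prob(\mathcal N<y)$. Since $\ell=o(w)$, each rescaled position converges in law to $\mathcal N$. As they are ordered, their difference tends to $0$ in probability.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{On the literature}
We are not aware of an earlier rigorous determination of the width of this front for the particle system, in any dimension.

\subsubsection{Reaction--diffusion equations}
The analysis of G\'alfi and R\'acz \cite{GR} is formal and concerns the equations with $R=kuv$ and equal diffusion rates. Koza \cite{Ko} extended it, still formally, to unequal rates; relation \eqref{def:J} appears there. Schenkel, Wittwer and Stubbe \cite{SWS} proved the $t^{1/6}$ asymptotics for the symmetric equations. For unequal rates, Crooks and Hilhorst \cite{CH} proved the convergence to a self-similar solution at the scale $\sqrt t$. These works all take the law of mass action as given.

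The elimination of the reaction term, which we took from \cite{GH}, has a long history: see \cite{GR}, and \cite{DHMP,GN} for strong competition. The energy used for \eqref{eq:outer} is the classical $H^{-1}$ norm of nonlinear diffusion.

\subsubsection{Predictions for the particle system}
Cornell and Droz \cite{CD} argued that the critical dimension is $2$. Krapivsky \cite{Kr} obtained the planar logarithm from a modified rate equation. In dimension one, simulations suggested anomalous exponents \cite{ALHS}. Barkema, Howard and Cardy \cite{BHC} attributed them to a logarithmic correction and predicted a Gaussian law. Their calculation treats the difference of the densities as a noisy heat equation, and Section \ref{sec:one} follows this idea. For equal rates, closed equations for the correlations of the difference, such as \eqref{eq:Gamma}, are also familiar to physicists; see for instance \cite{CSK}. What we add is their combination with the signs \eqref{eq:signs}, which remains effective when the rates differ and the equation is no longer closed.

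\subsubsection{Rigorous results for particle systems}
Spatially homogeneous initial data were studied by Bramson and Lebowitz \cite{BL1,BL2} for equal rates, in \cite{CRS,JJLS} for unequal rates, and in \cite{BP} when one species is immobile. Stefan problems were derived from two-species lattice gases in \cite{Fu,DFPV}. These hydrodynamic limits concern the macroscopic scale, at which the front has no thickness.

Rate constants given by escape probabilities go back to Smoluchowski. They have been justified for coalescing walks \cite{BK} and in kinetic limits \cite{HR}. The proof of \eqref{eq:upper}, which looks back over a short time and ignores all other particles, is in the spirit of \cite{BK}.

\subsection{On the standing assumptions}
\subsubsection{\ref{ass:pos}}
The positivity of both rates makes $\Phi$ bi-Lipschitz and permits the choice of $\kappa$ in dimension two. An immobile species leads to a different inner problem, which we do not treat.

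\subsubsection{\ref{ass:poi}}
The Poisson law gives both the signs \eqref{eq:signs} and the initial condition in \eqref{eq:Gamma}. With one particle per site, $\Gamma_{AA}$ is initially negative on the diagonal, and our proof does not apply as it stands.

\subsection{On the results}
\subsubsection{The direction of the front}
By \eqref{def:J}, $\gamma$ has the sign of $a^2D_A-b^2D_B$. At equal densities the faster species therefore advances, as it does for the traveling waves of \cite{GN,GH}. The dimension has no effect on $X$ and $J$. For $d\geq2$ it enters the result only through $k$.

\subsubsection{What is not proved}
For unequal rates, \eqref{eq:sharp} and \eqref{eq:outer} are integrated in time, and this is the origin of the set $E$. We expect that it can be removed. In dimension one, we have not treated unequal rates. Finally, our convergences say nothing about the far tails of $R_t$, hence nothing about its high moments.

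\appendix
\section{The inner profile}\label{app}
The following facts are classical. We include a proof for the reader's convenience.

\begin{thm}
Problem \eqref{eq:profile} has a unique solution. It is a decreasing bijection from $\R$ onto $(0,+\infty)$, the difference $\phi-y^-$ decays exponentially, $\phi(-y)=\phi(y)+y$, and $\int\phi''=1$.
\end{thm}

\begin{proof}
The function $y^-$ is a weak subsolution. The function $y^-+\Ai(|y|)/(2|\Ai'(0)|)$, where $\Ai$ is the Airy function, is of class $\mathcal C^1$ and is a supersolution. A solution therefore exists between the two. The map $p\mapsto p(p+y)$ is increasing on $[y^-,+\infty)$, so the maximum principle gives uniqueness. Since $\phi(-y)-y$ also solves \eqref{eq:profile}, the symmetry follows. A zero of $\phi$ would be a double zero and would force $\phi\equiv0$. Hence $\phi>0$ and $\phi''=\phi(y)\phi(-y)>0$. By convexity and the behavior at infinity, $\phi'$ increases from $-1$ to $0$.
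\end{proof}

\begin{thebibliography}{99}
\bibitem{ALHS} M. Araujo, H. Larralde, S. Havlin, H. E. Stanley, Scaling anomalies in reaction front dynamics of confined systems, \emph{Phys. Rev. Lett.} 71 (1993).
\bibitem{BHC} G. T. Barkema, M. J. Howard, J. L. Cardy, Reaction-diffusion front for $A+B\to\emptyset$ in one dimension, \emph{Phys. Rev. E} 53 (1996).
\bibitem{BK} J. van den Berg, H. Kesten, Asymptotic density in a coalescing random walk model, \emph{Ann. Probab.} 28 (2000).
\bibitem{BP} A. Bou-Rabee, C. Panagiotis, Sharpness and critical scaling of parking, arXiv:2609.02820.
\bibitem{BL1} M. Bramson, J. L. Lebowitz, Asymptotic behavior of densities for two-particle annihilating random walks, \emph{J. Stat. Phys.} 62 (1991).
\bibitem{BL2} M. Bramson, J. L. Lebowitz, Spatial structure in low dimensions for diffusion limited two-particle reactions, \emph{Ann. Appl. Probab.} 11 (2001).
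\bibitem{CRS} M. Cabezas, L. T. Rolla, V. Sidoravicius, Recurrence and density decay for diffusion-limited annihilating systems, \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{CSK} E. Cl\'ement, L. M. Sander, R. Kopelman, Source-term and excluded-volume effects on the diffusion-controlled $A+B\to0$ reaction in one dimension: rate laws and particle distributions, \emph{Phys. Rev. A} 39 (1989).
\bibitem{CD} S. Cornell, M. Droz, Steady-state reaction-diffusion front scaling for $mA+nB\to$ [inert], \emph{Phys. Rev. Lett.} 70 (1993).
\bibitem{CH} E. C. M. Crooks, D. Hilhorst, Self-similar fast-reaction limits for reaction-diffusion systems on unbounded domains, \emph{J. Differential Equations} 261 (2016).
\bibitem{DHMP} E. N. Dancer, D. Hilhorst, M. Mimura, L. A. Peletier, Spatial segregation limit of a competition-diffusion system, \emph{European J. Appl. Math.} 10 (1999).
\bibitem{DFPV} A. De Masi, T. Funaki, E. Presutti, M. E. Vares, Fast-reaction limit for Glauber--Kawasaki dynamics with two components, arXiv:1903.09172.
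\bibitem{DE} A. Dvoretzky, P. Erd\H{o}s, Some problems on random walk in space, \emph{Proc. Second Berkeley Symposium} (1951).
\bibitem{Fu} T. Funaki, Free boundary problem from stochastic lattice gas model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).
\bibitem{GR} L. G\'alfi, Z. R\'acz, Properties of the reaction front in an $A+B\to C$ type reaction-diffusion process, \emph{Phys. Rev. A} 38 (1988).
\bibitem{GH} L. Girardin, D. Hilhorst, Spatial segregation limit of traveling wave solutions for a fully nonlinear strongly coupled competitive system, arXiv preprint (2020).
\bibitem{GN} L. Girardin, G. Nadin, Travelling waves for diffusive and strongly competitive systems: relative motility and invasion speed, \emph{European J. Appl. Math.} 26 (2015).
\bibitem{HR} A. Hammond, F. Rezakhanlou, The kinetic limit of a system of coagulating Brownian particles, \emph{Arch. Ration. Mech. Anal.} 185 (2007).
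\bibitem{JS} J. Jacod, A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.
\bibitem{JJLS} T. Johnson, M. Junge, H. Lyu, D. Sivakoff, Particle density in diffusion-limited annihilating systems, \emph{Ann. Probab.} 51 (2023).
\bibitem{Ko} Z. Koza, The long-time behavior of initially separated $A+B\to0$ reaction-diffusion systems with arbitrary diffusion constants, \emph{J. Stat. Phys.} 85 (1996).
\bibitem{Kr} P. L. Krapivsky, Diffusion-limited annihilation with initially separated reactants, \emph{Phys. Rev. E} 51 (1995).
\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.
\bibitem{LL} G. F. Lawler, V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{SWS} A. Schenkel, P. Wittwer, J. Stubbe, Asymptotics of solutions in an $A+B\to C$ reaction-diffusion system, \emph{Physica D} 69 (1993).
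\bibitem{Si} J. Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987).
\end{thebibliography}

\end{document}
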